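\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand\bM{\mathbf M}\newcommand\bp{\mathbf p}\newcommand\bq{\mathbf q}
\newcommand\bm{\mathbf m}\newcommand\bn{\mathbf n}\newcommand\bl{\mathbf l}
\newcommand\br{\mathbf r}\newcommand\ba{\mathbf a}
\newcommand\C{\mathbb C}\newcommand\R{\mathbb R}\newcommand\K{\mathbb K}
\newcommand\cM{\mathcal M}\newcommand\cH{\mathcal H}
\newcommand\rmd{\mathrm d}\newcommand\rmi{\mathrm i}
\newcommand\ord{\operatorname{ord}}
\newcommand\sca[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}
\begin{document}

\begin{center}
{\Large\textbf{The Integrable Cases of the Kirchhoff Equations}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract}\\
We determine all integrable cases of the Kirchhoff equations for a rigid body
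in an ideal fluid, with no assumption on the symmetry of the body or on the
degree of the integral. An additional meromorphic first integral exists only in
the cases of Kirchhoff, Clebsch, Steklov, Lyapunov and Sokolov. On the zero level
of the area integral exactly three more cases have an additional rational
integral: those of Chaplygin and of Sokolov and Tsiganov, and one with a quartic
integral which appears to be new. The proof studies variational equations along
solutions of limit systems and needs no computer algebra.

\medskip\noindent\textbf{R\'esum\'e}\\
Nous d\'eterminons tous les cas int\'egrables des \'equations de Kirchhoff. Une
int\'egrale m\'eromorphe suppl\'ementaire n'existe que dans les cas de Kirchhoff,
Clebsch, Steklov, Liapounov et Sokolov. Sur le niveau nul de l'int\'egrale des
aires, il y a exactement trois autres cas poss\'edant une int\'egrale rationnelle
suppl\'ementaire, dont un semble nouveau.\par}

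\section{Equations of motion and motivation}

A rigid body moving by inertia in an unbounded ideal fluid obeys the Kirchhoff
equations
\begin{equation}\label{eq:K}
\dot\bM=\bM\times\frac{\partial H}{\partial\bM}
+\bp\times\frac{\partial H}{\partial\bp},\qquad
\dot\bp=\bp\times\frac{\partial H}{\partial\bM}.
\end{equation}
Here $\bM$ and $\bp$ are the impulsive moment and the impulsive force in a frame
attached to the body, and
\[
H=\tfrac12\sca{\bM}{A\bM}+\sca{\bM}{B\bp}+\tfrac12\sca{\bp}{C\bp}.
\]
The three matrices are real, $A$ and $C$ are symmetric, and $A$ is positive
definite. When they are diagonal, their entries are denoted by $a_i,b_i,c_i$.

The system is Hamiltonian for the bracket
$\{M_i,M_j\}=\epsilon_{ijk}M_k$, $\{M_i,p_j\}=\epsilon_{ijk}p_k$,
$\{p_i,p_j\}=0$, whose Casimirs are the area integral $H_1=\sca{\bM}{\bp}$ and
$H_2=\sca{\bp}{\bp}$. We call it \emph{integrable} if it has a first integral
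which is real or complex meromorphic near the origin and functionally independent
of $H,H_1,H_2$. Up to a homothety, every real four-dimensional symplectic leaf is
the real part of
\[
\cM_s=\{(\bM,\bp)\in\C^6\mid H_1=s,\ H_2=1\},\qquad s\in\R .
\]
The system is \emph{integrable on $\cM_s$} if it has there a rational first
integral independent of $H$.

These properties are preserved by a rotation of the frame, by a shift of its
origin $\bM\mapsto\bM+\br\times\bp$, by adding multiples of $H_1,H_2$ to $H$, and
by multiplying $H$ by a positive number. All cases below are understood up to
these operations. Dots stand for cyclic permutations of indices. Five integrable
cases are known, see \cite{BM,WE}.
\begin{enumerate}
\item Kirchhoff (1870): $A,B,C$ are diagonal, and $a_1=a_2$, $b_1=b_2$, $c_1=c_2$.
\item Clebsch (1871): $B=0$, $A$ and $C$ are diagonal, and $(c_2-c_3)/a_1+\dots=0$.
\item Steklov (1893): $A,B,C$ are diagonal, $b_1=\sigma a_2a_3,\dots$, and
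$c_1=\sigma^2a_1(a_2-a_3)^2,\dots$. The additional integral is
\begin{equation}\label{eq:St}
\Sigma_\sigma=\tfrac12\sca{\bM}{\bM}-\sigma\sca{\bM}{A\bp}
+\tfrac12\sigma^2\bigl((a_2-a_3)^2p_1^2+\dots\bigr).
\end{equation}
\item Lyapunov (1893): $A=I$, $B$ and $C$ are diagonal, and $c_1=(b_2-b_3)^2,\dots$.
\item Sokolov \cite{So1}: $2H=M_1^2+M_2^2+2M_3^2+2\alpha M_3p_1-\alpha^2p_3^2$.
\end{enumerate}
In each of them the additional integral is a homogeneous polynomial. Two further
cases are known to be integrable on $\cM_0$, with an integral $F$. In cases 6--8
we take $\alpha\ne0$.
\begin{enumerate}\setcounter{enumi}{5}
\item Chaplygin: $2H=M_1^2+M_2^2+2M_3^2+\alpha(p_1^2-p_2^2)$, with
\[F=(M_1^2-M_2^2+\alpha p_3^2)^2+4M_1^2M_2^2.\]
\item Sokolov and Tsiganov \cite{ST}:
$2H=M_1^2+M_2^2+4M_3^2+4\alpha M_3p_1-\alpha^2p_3^2$, with
\[F=M_3\bigl((M_1-\alpha p_3)^2+M_2^2\bigr).\]
\end{enumerate}

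The problem of finding all integrable cases goes back to the nineteenth century.
The two results closest to ours are the following \cite{KO,So1}.

\begin{theorem}[Kozlov and Onishchenko, 1982]
Let $A$ be diagonal with distinct $a_i$, and let $B$ be symmetric. If there is an
additional integral analytic in $\R^6$, then $B$ is diagonal and
$(b_2-b_3)/a_1+\dots=0$. For $B=0$ only the Clebsch case is possible.
\end{theorem}

\begin{theorem}[Sokolov, 2001]
If $a_1=a_2\ne a_3$, an additional polynomial integral of degree four exists only
in cases 1 and 5.
\end{theorem}

\begin{remark}
Further necessary conditions are due to Sal'nikova \cite{Sal}, Sadetov
\cite{Sa1,Sa2} and Borisov \cite{Bo}. As noted in \cite{So2}, the matrices are
diagonal in \cite{Sa1}, and the $a_i$ are distinct in \cite{Bo}. For distinct
$a_i$ the list of integrable cases is regarded as known \cite{WE}. The difficulty
lies in a multiple eigenvalue of $A$ together with non-diagonal $B$ and $C$,
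where case 5 went unnoticed for a century. Wolf and Efimovskaya \cite{WE} extended
the computer search for quartic integrals with $a_1=a_2\neq a_3$ to Hamiltonians
with linear terms and to the level $H_1=0$.
\end{remark}

The list for $\cM_0$ turns out to be incomplete. The following case is absent
from \cite{WE}, and we have not found it elsewhere.
\begin{enumerate}\setcounter{enumi}{7}
\item $2H=M_1^2+M_2^2+M_3^2+2\alpha M_3p_1-4\alpha^2p_3^2$, with
\[F=M_3^2\bigl(M_2^2+(M_3+2\alpha p_1)^2\bigr).\]
\end{enumerate}
Indeed, with $W=M_3+2\alpha p_1$ equations \eqref{eq:K} give
\[
\dot M_3=-\alpha p_2M_3,\quad \dot W=\alpha(p_2W-2p_3M_2),\quad
\dot M_2=\alpha(p_2M_2+2p_3W-H_1),
\]
so $\dot F=-2\alpha M_2M_3^2H_1$. We prove that nothing else is missing.

\begin{theorem}\label{thm:A}
If the Kirchhoff equations are integrable on some $\cM_s$, then $H$ belongs to
one of cases 1--8. These are exactly the cases integrable on $\cM_0$.
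\end{theorem}

\begin{theorem}\label{thm:B}
The following are equivalent: the Kirchhoff equations are integrable; they are
integrable on one leaf $\cM_s$ with $s\neq0$; $H$ belongs to one of cases 1--5.
\end{theorem}

The analogous problem for the heavy top was treated by Maciejewski and
Przybylska \cite{MP}, using the theories of Ziglin \cite{Zi} and Morales-Ramis
\cite{Mo}. They pass to a frame adapted to a pendulum-like solution, write the
variational equation on the Riemann sphere, and decide by local exponents and a
count of degrees whether the solutions required by integrability exist. Parameters
which survive are tested on a second solution. We also use local exponents and
counts of degrees, working with limits of $H$ under complex
rescalings. Rescaling an algebraic integral goes back to Husson \cite{Hu}. The
ordering of monomials along a Newton polygon and the use of reflections are
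suggested by the work of Kozlov and Treshchev \cite{KT} on Toda chains.

Section~\ref{sec:th} gives the obstructions we need, and Section~\ref{sec:ps} the
particular solutions. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in
Sections~\ref{sec:A} and~\ref{sec:B}, without using Theorems 1 and 2. Comments and
an Appendix with two auxiliary proofs close the paper.

\section{Theory}\label{sec:th}

Let $\K$ be the field of rational functions on an irreducible complex variety and
$\delta$ a parameter. Differentials are taken at fixed $\delta$. The first lemma
is due to Ziglin \cite{Zi}; its proof is recalled in the Appendix.

\begin{lemma}\label{lem:Z}
Let $f_1,\dots,f_k\in\K[[\delta]]$ have independent constant terms, and let
$F\in\K((\delta))$ satisfy $\rmd f_1\wedge\dots\wedge\rmd f_k\wedge\rmd F\ne0$.
Then some polynomial in $f_1,\dots,f_k,F,\delta^{\pm1}$ lies in $\K[[\delta]]$ and
has a constant term independent of those of the $f_i$.
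\end{lemma}

Now let the variety be symplectic of dimension four. Consider a family
$H^\delta\in\K(\delta)$, regular at $\delta=0$, with non-constant $H^0$. We call it
integrable if it commutes with some $F\in\K(\delta)$ such that
$\rmd H^\delta\wedge\rmd F\ne0$. By Lemma~\ref{lem:Z} we can, and always do, take
\[
F=F_0+\delta F_1+\cdots,\qquad \rmd H^0\wedge\rmd F_0\neq0 .
\]
We write $\dot S=\{H^0,S\}$. Let $H^\delta=H^0+\delta^rK+O(\delta^{r+1})$. Suppose
that every complex phase curve of $H^0$ through a small ball carries a closed
loop, depending continuously on the curve. The integral $\Pi=\oint K\,\rmd t$ is a
local first integral of $H^0$, which we call a \emph{period}.

\begin{lemma}\label{lem:per}
Any two periods of an integrable family satisfy
$\rmd H^0\wedge\rmd\Pi_1\wedge\rmd\Pi_2=0$. Suppose also that they are non-zero,
and that $\{J,\Pi_i\}=\nu_i\Pi_i$ with non-zero integers $\nu_i$, where $J$ is an
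integral of $H^0$ independent of $H^0$. Then $\Pi_1^{\nu_2}/\Pi_2^{\nu_1}$ is
locally a function of $H^0$ alone.
\end{lemma}

\begin{proof}
The terms of order $r$ in $\{H^\delta,F\}=0$ give $\{F_0,K\}=\dot F_r$. On a
generic phase curve we can move the loop off the poles of $F_0$ and $F_r$. The
flow of $F_0$ carries it to loops on nearby curves and preserves $\rmd t$. Hence
$\{F_0,\Pi\}=\oint\dot F_r\,\rmd t=0$. So every period is locally a function of
$H^0$ and $F_0$, which gives the first claim and $\{\Pi_1,\Pi_2\}=0$. The quotient
commutes with $H^0$ and $J$, so it equals $\Psi(H^0,J)$, and
$0=\{\Psi,\Pi_1\}=\nu_1\Pi_1\,\partial_J\Psi$.
\end{proof}

We call $H^0$ \emph{non-degenerate} if it does not have three independent rational
integrals. A function $T\in\K$ is \emph{exact} if $T=\dot S$ for some $S\in\K$.

\begin{lemma}\label{lem:ex}
Let $H^\delta$ be integrable and $H^0$ non-degenerate. If $\Sigma\in\K[[\delta]]$
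and $\{H^\delta,\Sigma\}=\delta^jT+O(\delta^{j+1})$, then $T$ is exact.
\end{lemma}

\begin{proof}
For $j=0$ take $S=\Sigma_0$. For $j>0$ the constant term $\Sigma_0$ is an integral
of $H^0$, so $P(H^0,F_0,\Sigma_0)=0$ for a non-zero polynomial $P$. Choose $P$ of
least degree in its last argument. Then $c=\partial_3P(H^0,F_0,\Sigma_0)$ is a
non-zero integral of $H^0$. The series $P(H^\delta,F,\Sigma)/\delta$ lies in
$\K[[\delta]]$, and its bracket with $H^\delta$ is $\delta^{j-1}cT+O(\delta^j)$. By
induction $cT$ is exact, hence so is $T$.
\end{proof}

\section{Particular solutions and variational equations}\label{sec:ps}

Put
\[
e=M_1+\rmi M_2,\quad f=M_1-\rmi M_2,\quad h=M_3,\quad
x=p_1+\rmi p_2,\quad y=p_1-\rmi p_2,\quad z=p_3 .
\]
We multiply the bracket by $\rmi$, which only rescales the complex time. On the
leaf $H_1=\chi$, $H_2=\rho$ we use the coordinates $h$, $x$, $w=-e/x$ and
$g=h+zw$. Their non-zero brackets are
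\[
\{h,x\}=x,\qquad\{g,x\}=x,\qquad\{g,w\}=-w,
\]
whatever $\chi$ and $\rho$ are. Thus $\K=\C(h,g,x,w)$, and
\begin{equation}\label{eq:co}
\begin{gathered}
z=\frac{g-h}{w},\quad e=-xw,\quad y=\frac{\rho-z^2}{x},\quad
f=\frac{2\chi+\rho w-z(g+h)}{x},\\
\sca{\bM}{\bM}=ef+h^2=g^2-2\chi w-\rho w^2 .
\end{gathered}
\end{equation}
We give $e,f,h,x,y,z,w$ the weights $(1,0)$, $(-1,0)$, $(0,0)$, $(1,1)$, $(-1,1)$,
$(0,1)$, $(0,-1)$. For $\chi=\rho=0$ a monomial $\psi$ of weight $(m,n)$ satisfies
$\{h,\psi\}=m\psi$ and $\{g,\psi\}=n\psi$.

For integers $\mu,\nu,N\ge0$ we define a family $\cH(\mu,\nu,N)$. Multiply each
monomial of $H$ of weight $(m,n)$ by $\delta^{\nu n-\mu m}$, and then substitute
\eqref{eq:co} with
\[
\rho=\delta^N,\qquad\chi=s\delta^{N+\nu}.
\]
\emph{If $H$ is integrable on $\cM_s$, all these families which are regular at
$\delta=0$ are integrable.} Indeed, the rescaling of monomials is a Poisson map,
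namely a complex rotation composed with a dilation of $\bp$. It takes our leaf to
$H_1=s\delta^{N+2\nu}$, $H_2=\delta^{N+2\nu}$, which is homothetic to $\cM_s$. The
homothety may involve $\sqrt\delta$, but this root disappears if the integral is
even in $(\bM,\bp)$. An even additional integral exists, since we may replace $F$
by its sum or its product with $F(-\bM,-\bp)$.

\subsection{Case of distinct $a_i$}\label{ss:E}

Let $A$ be diagonal with distinct entries. The limit of $\cH(0,1,0)$ is the
Euler-Poinsot system on $\cM_0$, which in the original time reads
$\dot\bM=\bM\times A\bM$, $\dot\bp=\bp\times A\bM$.

This system is non-degenerate. During one real period $T$ of $\bM(t)$, the vector
$\bp$ turns around $\bM$ through the angle $2H^0T/|\bM|$ minus the solid angle
enclosed by $\bM(t)$, up to sign \cite{Mon}. This analytic function is unbounded
near the separatrix, hence not constant. So the real two-dimensional tori with
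dense orbits are dense in an open set, and every rational integral depends on
$H^0$ and $\sca{\bM}{\bM}$.

The components of a generic $\bM(t)$ are multiples of the three Jacobi functions.
There are four poles, and near each of them $\bM=\bm/t+O(t)$ is odd in the local
time. The residues satisfy $\bm\times A\bm=-\bm$. They represent the four common
points $(\pm m_1:\pm m_2:\pm m_3)$ of the conics $\sca{\bm}{\bm}=0$ and
$\sca{\bm}{A\bm}=0$, and $m_1m_2m_3\ne0$. A quadratic form vanishing at these
four points belongs to the pencil spanned by $I$ and $A$.

The skew map $\bp\mapsto\bp\times A\bm$ has eigenvalues $0,\pm1$. Hence the
equation for $\bp$ has an even solution $\bq=A\bm+O(t^2)$, and $\sca{\bq}{\bq}=-1$.
The constant $\sca{\bM}{\bq}$ is odd in $t$, so it is zero. Thus the solutions
orthogonal to $\bM$ are spanned by
\begin{equation}\label{eq:q}
\bq=A\bm+O(t^2),\qquad \bM\times\bq=-\bm/t+O(t).
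\end{equation}

\subsection{Case $a_1=a_2$}\label{ss:S}

Let $A=\operatorname{diag}(1,1,a)$ and $\kappa=a-1>-1$. A shift of the origin adds
$\sca{\br}{\bp\times A\bM}$ to the bilinear part of $H$, so it can remove $M_1p_3$,
$M_2p_3$ and $M_1p_2-M_2p_1$. After subtracting Casimirs we get
\begin{equation}\label{eq:nf}
\begin{split}
H={}&\tfrac12(ef+ah^2)+\beta_2ex+\bar\beta_2fy+h(\beta_1x+\bar\beta_1y)+\beta_0hz\\
&+\gamma_2x^2+\bar\gamma_2y^2+z(\gamma_1x+\bar\gamma_1y)+\gamma_0z^2 ,
\end{split}
\end{equation}
with real $\beta_0,\gamma_0$. If $\beta_2=\beta_1=\gamma_2=\gamma_1=0$, this is
case 1. Otherwise $H$ is of one of three types. In the table, $(m,n)$ is the
weight of $u$.
\begin{center}
\begin{tabular}{|c|l|c|c|c|}\hline
type&condition&$U$&$u$&$(m,n)$\\\hline
(i)&$\beta_2\ne0$&$\beta_2ex$&$U$&$(2,1)$\\
(ii)&$\beta_2=0$, $(\beta_1,\gamma_2)\ne(0,0)$&$\beta_1hx+\gamma_2x^2$&$x$&$(1,1)$\\
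(iii)&$\beta_2=\beta_1=\gamma_2=0\ne\gamma_1$&$\gamma_1xz$&$U$&$(1,2)$\\\hline
\end{tabular}
\end{center}
The family $\cH(n,m,N)$ equals
\begin{equation}\label{eq:fam}
H^0+\sum_{r\ge1}\delta^rK_r-\tfrac12\delta^Nw^2+O(\delta^{N+1}),\qquad
H^0=\tfrac12(g^2+\kappa h^2)+U,
\end{equation}
where the $K_r$ are evaluated at $\chi=\rho=0$. The first of them are
\begin{itemize}
\item[(i)] $K_1=\beta_1hx$, \ $K_2=\beta_0hz+\gamma_2x^2$, \
$K_3=\bar\beta_1hy+\gamma_1xz$, \ $K_4=\bar\beta_2fy+\gamma_0z^2$;
\item[(ii)] $K_1=(\beta_0h+\gamma_1x)z$, \ $K_2=(\gamma_0-\bar\beta_1h/x)z^2$;
\item[(iii)] $K_1=\beta_0hz$.
\end{itemize}
Also, $\cH(2n,2m,1)=H^0-\frac12\delta w^2+O(\delta^2)$. We put
\[
J=mg-nh,\qquad v=\kappa mh+ng,\qquad q=\kappa m^2+n^2 .
\]
The function $J$ commutes with $H^0$, and $\{J,K_r\}=rK_r$. Our particular
solutions project onto the curves $\Gamma$ given by $H^0=E$, $J=\text{const}$ in
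the space of $(h,g,u)$. We take $(E,J)$ generic, that is, outside countably many
algebraic curves. Then $\Gamma$ is a smooth irreducible conic or a line. The
vector field vanishes on $\Gamma$ only where $u=0$. There $u$ is a local
coordinate and $\dot u=vu+O(u^2)$.

Let $\psi$ be a Laurent monomial in $x,z,w$ which commutes with $U$ and whose
weight $(m',n')$ is not proportional to $(m,n)$. Then
$\dot\psi=(\kappa m'h+n'g)\psi$. For $P\in\C[h,g,u,u^{-1}]$ consider the equation
$(R\psi)\dot{}=P\psi$, that is,
\begin{equation}\label{eq:ve}
\dot R+(\kappa m'h+n'g)R=P .
\end{equation}

\begin{lemma}\label{lem:ve}
Let $\kappa\neq0$.
\begin{enumerate}
\item[(a)] $H^0$ is non-degenerate.
\item[(b)] If $P\psi$ is exact, then \eqref{eq:ve} has a solution $R\in\C(h,g,u)$.
The finite poles of $R$ on $\Gamma$ are those of $P$, with the same orders.
\item[(c)] If $H$ is integrable on $\cM_s$, then $w^2$ is exact, and so is $K_r$
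whenever $K_1=\dots=K_{r-1}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point with $u=0$ the exponent of the homogeneous equation \eqref{eq:ve} is
$-(\kappa m'h+n'g)/v$. As $\kappa\ne0$, it is not constant, so it is irrational on
a generic $\Gamma$. Hence the homogeneous equation has no non-zero rational
solution, and the left side of \eqref{eq:ve} preserves the order of a pole at such
a point. At other finite points it raises the order of a pole.

Let $\varphi=x$ for type (i) and $\varphi=z$ otherwise. Then
$\K=\C(h,g,u)(\varphi)$, and $\{H^0,\cdot\}$ preserves the degree in $\varphi$.
Expand a rational integral in a Laurent series in $\varphi$. By the above, only
the term of degree zero survives, and it is constant on $\Gamma$. This proves (a).
Expanding a primitive of $P\psi$ in the same way proves (b). For (c), apply
Lemma~\ref{lem:ex} with $\Sigma=J$ to $\cH(2n,2m,1)$ and to $\cH(n,m,r+1)$.
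\end{proof}

Up to a constant factor, \eqref{eq:ve} is the variational equation for $J$ under
the perturbation $P\psi$, divided by $\psi$. Its Galois group acts on solutions by
affine maps and contains a multiplier of infinite order. So its identity component
is Abelian exactly when there is a rational solution. Lemma~\ref{lem:ve} is thus
the Morales-Ramis condition in our setting.

For types (i) and (iii), $g$ is a global coordinate on $\Gamma$, and
$\dot g=-nu=Q(g)$, where respectively
\begin{equation}\label{eq:Q}
Q=\tfrac12\bigl(g^2+\kappa(2g-J)^2\bigr)-E,\qquad
Q=g^2+\tfrac14\kappa(g-J)^2-2E .
\end{equation}

For type (ii) we have $g=h+J$, $\dot h=-\beta_1hx-2\gamma_2x^2$ and $\dot x=xY$,
where $Y=ah+J+\beta_1x$. The conic is
\begin{equation}\label{eq:con}
Y^2=k^2+2\beta_1Jx+D^2x^2,\qquad k^2=2aE-\kappa J^2,\qquad D^2=\beta_1^2-2a\gamma_2,
\end{equation}
and $g=(Y-\beta_1x+\kappa J)/a$. The form $\rmd t=\rmd x/(xY)$ is regular and
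non-zero at infinity. If $D\neq0$, put
\begin{gather*}
\varepsilon=\frac{\beta_1}{D},\qquad\theta_1=\frac{1-\varepsilon}{a},\qquad
\theta_2=\frac{1+\varepsilon}{a},\\
\xi=-\frac{Y+Dx+\varepsilon J}{2},\qquad\Delta=\frac{k^2-\varepsilon^2J^2}{4}.
\end{gather*}
Then $\Delta/\xi=-(Y-Dx-\varepsilon J)/2$, so $\xi$ is a global coordinate, and
\begin{equation}\label{eq:xi}
\dot\xi=\Delta-\varepsilon J\xi-\xi^2,\qquad
g=-\theta_1\xi-\theta_2\frac{\Delta}{\xi}+\frac{\kappa+\varepsilon^2}{a}J .
\end{equation}
The points at infinity $\infty_1$ and $\infty_2$ are $\xi=\infty$ and $\xi=0$. In
the local time, $g=-\theta_i/t+O(1)$ at $\infty_i$. For $\psi=z^l$ or $\psi=w^{-l}$
equation \eqref{eq:ve} reads $\dot R+lgR=P$. Therefore at $\infty_i$ a non-zero
solution satisfies
\begin{equation}\label{eq:ord}
\ord R=\ord P+1\neq l\theta_i\qquad\text{or}\qquad\ord R=l\theta_i\le\ord P .
\end{equation}

\subsection{Case $A=I$. Second family of particular solutions}\label{ss:I}

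For $A=I$ a shift makes $B$ symmetric. We use $\cH(0,0,1)$ and the coordinates
$g,x,e$ and $\zeta=z/x$, whose non-zero brackets are $\{g,x\}=x$ and
$\{e,\zeta\}=-1$. Write a vector as $(V_1+\rmi V_2,V_1-\rmi V_2,V_3)$, and put
$\bn=(1,-\zeta^2,\zeta)$, $\bl=(0,1,0)$. In this subsection a prime denotes
$\rmd/\rmd\zeta$. By \eqref{eq:co},
\[
\bp=x\bn+\frac\rho x\,\bl,\qquad
\bM=e\bn+g\bn'+\Bigl(\frac{2\chi}{x}-\frac{\rho e}{x^2}\Bigr)\bl .
\]
The quartics $b(\zeta)=\sca{\bn}{B\bn}$ and $c(\zeta)=\frac12\sca{\bn}{C\bn}$
determine $B$ and $C$ up to multiples of $I$. Assume $b\not\equiv0$. The family is
$H^0+\delta(K^{(0)}+sK^{(1)})+O(\delta^2)$, where
\begin{gather*}
H^0=\tfrac12g^2+x\bigl(eb+\tfrac12gb'\bigr)+x^2c,\\
K^{(0)}=-\frac{e^2}{2x^2}+\frac gx\sca{\bn'}{B\bl}+\sca{\bn}{C\bl},\qquad
K^{(1)}=\frac ex+2\sca{\bn}{B\bl}.
\end{gather*}
Put $X=xb$, $L=b'/(2b)$ and $H^0=k^2/2$. Then $\dot\zeta=-X$, and along a phase
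curve
\begin{equation}\label{eq:ge}
g=LX-X',\qquad e=g'-Lg-\frac{2cX}{b^2},\qquad
Xg'=\frac{k^2-g^2}{2}+\frac{cX^2}{b^2}.
\end{equation}
Eliminating $g$, we obtain $2XX''-X'^2+4VX^2+k^2=0$. This says that $X$ is the
product of two solutions, with Wronskian $k$, of
\begin{equation}\label{eq:lin}
\phi''+V\phi=0,\qquad V=\frac{c}{2b^2}-\frac{L'}{2}-\frac{L^2}{4}.
\end{equation}
Let $Z$ be a ratio of two independent solutions. Take $\zeta_1\ne\zeta_2$ in a
small disc on which $b\ne0$ and $Z$ is finite and injective, and put
$Z_i=Z(\zeta_i)$. The solution $X$ with zeros $\zeta_1,\zeta_2$ and
$X'(\zeta_1)=k$ is
\[
X=k\,\frac{(Z-Z_1)\bigl(1+\tau(Z-Z_1)\bigr)}{Z'},\qquad\tau=\frac1{Z_1-Z_2}.
\]
Thus $k,\zeta_1,\zeta_2$ are local coordinates on the set of phase curves, and small
circles around $\zeta_1$ and $\zeta_2$ are closed loops on these curves.

Let $\Pi^{(j)}(\zeta_1,\zeta_2)$ be the residue of
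$K^{(j)}\rmd t=-K^{(j)}\rmd\zeta/X$ at $\zeta_1$. By \eqref{eq:ge}, $g$ and $e$ are
linear in $\tau$, and the coefficient of $\tau$ in $e(\zeta_1)$ is
$-2kZ'(\zeta_1)$. Expanding the negative powers of $1+\tau(Z-Z_1)$, we see that
$\Pi^{(j)}$ is a polynomial in $\tau$ with coefficients depending on $\zeta_1$ and
$k$. Its leading term comes from $e^2b^2/(2X^3)$ for $j=0$ and from $-eb/X^2$ for
$j=1$:
\begin{equation}\label{eq:Pi}
\Pi^{(0)}=\frac{12}{k}\,(b^2Z'^4)(\zeta_1)\,\tau^4+\cdots,\qquad
\Pi^{(1)}=-\frac{4}{k}\,(bZ'^2)(\zeta_1)\,\tau^2+\cdots .
\end{equation}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

In all lemmas of this section $H$ is integrable on $\cM_s$ for one real $s$. We
proceed according to the number of distinct eigenvalues of $A$.

\subsection{Three eigenvalues}

\begin{lemma}\label{lem:3}
If the $a_i$ are distinct, then $H$ belongs to case 2 or 3.
\end{lemma}

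\begin{proof}
Let $\Sigma$ be a polynomial, and let $T$ be the part of lowest degree in $\bp$ of
its derivative along \eqref{eq:K}. By Lemma~\ref{lem:ex}, applied to $\cH(0,1,0)$
and $\Sigma(\bM,\delta\bp)$, the function $T$ is exact. So $T\,\rmd t$ has zero
residues along generic solutions of Section~\ref{ss:E}. A residue is a homogeneous
polynomial in the solution $\bp$. Hence it vanishes on the whole span of
\eqref{eq:q}. We use this three times.

A shift adds to $BA$ an arbitrary skew matrix, so we may assume that $BA$ is
symmetric. For $\Sigma=\frac12\sca{\bM}{\bM}$ we have
$T=\sca{\bM}{B(\bM\times\bp)}$. Taking $\bp=\bM\times\bq$ gives
$\sca{\bm}{BA\bm}=0$ at all four poles. So $BA$ is a combination of $I$ and $A$.
After subtracting a multiple of $H_1$, we have $B=\sigma\hat A$, where
$\hat A=(\det A)A^{-1}$.

Write $C=C_\sigma+\tilde C$, where $C_\sigma$ is the matrix of case 3. For
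$\Sigma=\Sigma_\sigma$ from \eqref{eq:St} we have
$T=\sca{\bM\times\bp}{\tilde C\bp}$. Taking $\bp=\bq$ gives
$\sca{\bm}{\tilde CA\bm}=0$. So $\tilde CA+A\tilde C$ is a combination of $I$ and
$A$. The map $\tilde C\mapsto\tilde CA+A\tilde C$ is injective, because $A$ is
positive definite. Hence $\tilde C=\lambda\hat A$ after subtracting a multiple of
$H_2$.

Finally, the derivative of $\Sigma_\sigma-\frac12\lambda\sca{\bp}{A\bp}$ is
\[
2\sigma\lambda\det(\bp,A\bp,\hat A\bp)
=2\sigma\lambda(a_1-a_2)(a_2-a_3)(a_3-a_1)\,p_1p_2p_3 .
\]
For $\bp=\bq+\eta\,\bM\times\bq$, the coefficient of $\eta$ in the residue of
$p_1p_2p_3$ is $-m_1m_2m_3(a_2a_3+\dots)\ne0$. Hence $\sigma\lambda=0$.
\end{proof}

\subsection{Two eigenvalues}

Here $H$ has the form \eqref{eq:nf} with $\kappa\neq0$, and we use
Lemma~\ref{lem:ve} throughout.

\begin{lemma}\label{lem:iii}
$H$ is not of type (iii).
\end{lemma}

\begin{proof}
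Since $w^2=(g+J)^2/(4z^2)$ is exact, the equation $Q\,\partial_gR-2gR=(g+J)^2$ has
a polynomial solution. The operator sends $g^j$ to $(jq/4-2)g^{j+1}+\cdots$. As
$q=4+\kappa>3$ and $q\neq4$, this coefficient is non-zero for $j\ge2$. So
$R=r_0+r_1g$, with $r_1(q/4-2)=1$ and $r_1(\kappa J^2/4-2E)=J^2$. This fails for
generic $E$.
\end{proof}

\begin{lemma}\label{lem:pos}
If $H$ is of type (i) or (ii), then $\kappa>0$.
\end{lemma}

\begin{proof}
First, $q\ne0$. For type (ii), $q=a$. For type (i) with $q=0$ the polynomial $Q$
is linear, so the equation $Q\,\partial_gR-2gR=1$ for $w^2$ has no polynomial
solution.

By Lemma~\ref{lem:Z}, the limit $H_*=H^0-\frac12w^2$ of $\cH(n,m,0)$ has an
additional rational integral $F$. We may take $F\in\C(h,g,u,w)$. For type (ii) this
field is $\K$. For type (i), $u=-\beta_2x^2w$, and we symmetrise $F$ under
$x\mapsto-x$. The vector field of $H_*$ is polynomial in $h,g,u,w$. The
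derivatives of $h$ and $g$ vanish on the plane $u=w=0$, and those of $u$ and $w$
are $u(v+O(u))$ and $-gw$.

We claim that any non-zero rational integral $P_1/P_2$, written in lowest terms,
has a well defined non-zero restriction to this plane. Both $P_i$ have the same
polynomial logarithmic derivative $\Lambda$. Write $P_1=u^iw^j\tilde P$, with
$\tilde P$ divisible by neither $u$ nor $w$. Let $l$ be the order in $u$ of
$\tilde P|_{w=0}$, and $l'$ the order in $w$ of $\tilde P|_{u=0}$. On the plane, the
logarithmic derivative of $\tilde P$ equals both $lv$ and $-l'g$. As $v$ and $g$ are
linearly independent, $l=l'=0$, and so $\Lambda=iv-jg$ there. The same holds for
$P_2$, necessarily with the same $i,j$. Hence $i=j=0$, which proves the claim.

Apply the claim to all polynomials in $H_*$ and $F$. It shows that the restriction
$\Phi(h,g)$ of $F$ is algebraically independent of $g^2+\kappa h^2$.

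On $u=0$, the integral $F$ is constant along the conics $h=\text{const}$,
$g^2-w^2=\text{const}$. On $w=0$, it is constant along the conics $\Gamma$. A
generic conic of either family meets the plane in two points, which are exchanged
respectively by
\[
S_1(h,g)=(h,-g),\qquad S_2(h,g)=(h,g)-\frac{2v}{q}(m,1).
\]
So $S_1S_2$ fixes the field $\C(g^2+\kappa h^2,\Phi)$, over which $\C(h,g)$ is
finite. Thus $S_1S_2$ has finite order, and its trace $4/q-2$ lies in $[-2,2]$.
This gives $q=1+\kappa m^2\ge1$, so $\kappa>0$.
\end{proof}

\begin{lemma}\label{lem:i}
$H$ is not of type (i).
\end{lemma}

\begin{proof}
Now $\kappa>0$, $h=2g-J$, $z=(J-g)/w$ and $x^2=Q/(\beta_2w)$. The polynomial $Q$
has leading coefficient $q/2>0$. For each $\psi$ below, the coefficient of $g$ in
$\dot\psi/\psi$ is positive. So the left side of \eqref{eq:ve} raises any
non-negative degree in $g$ by exactly one.

For $K_1$ take $\psi=x$. Then $R$ is a constant, and
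$R\bigl((1+2\kappa)g-\kappa J\bigr)=\beta_1(2g-J)$. Hence $\beta_1=0$.

For $K_2$ take $\psi=1/w$, and put $\gamma=\gamma_2/\beta_2$. Then $R=r_0+r_1g$, and
\[
(r_1-\gamma)Q+r_1g^2+r_0g=\beta_0(2g-J)(J-g).
\]
The coefficient of $g^2$ shows that $r_1$ does not depend on $E$ and $J$. The free
term reads $(r_1-\gamma)(\kappa J^2/2-E)=-\beta_0J^2$. So $r_1=\gamma$ and
$\beta_0=0$, and then $\gamma=0$.

For $K_3$ take $\psi=x/w$. Then $R$ is a constant, and
$R\bigl((2+2\kappa)g-\kappa J\bigr)=\gamma_1(J-g)$. Hence $\gamma_1=0$.

For $K_4$ take $\psi=w^{-2}$. Since $fy=z^3(g+h)/x^2$, we get $R=S/Q$, where $S$ is
a polynomial of degree at most three and
\begin{equation}\label{eq:S}
Q\,\partial_gS+(2g-\partial_gQ)S=|\beta_2|^2(J-g)^3(3g-J)+\gamma_0(J-g)^2Q .
\end{equation}
Comparison of coefficients, carried out in the Appendix, gives $\beta_2=0$. This is
a contradiction.
\end{proof}

\begin{lemma}\label{lem:ii}
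If $H$ is of type (ii), then it belongs to case 5, 6 or 7.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pos}, $a>1$. Exactness of $w^2$ gives a function $R$ on $\Gamma$
without finite poles such that
\begin{equation}\label{eq:w2}
\dot R-2gR=1 .
\end{equation}
If $D=0$, then $\beta_1\ne0$, and $g$ has a double pole at the only point at
infinity. So $R$ vanishes there, and $R=0$, which is absurd. Thus $D\ne0$.

\emph{Neither $2\theta_i$ is a negative integer.} Otherwise, changing the sign of
$D$ if necessary, let $2\theta_2=-N<0$. By \eqref{eq:ord}, $N\ge2$ and $R$ vanishes
at $\infty_2$. So $R$ has a pole at $\infty_1$, of order
$n_1=2\theta_1=N+4/a\ge3$, and $R=\sum_{j=1}^{n_1}r_j\xi^j$. By \eqref{eq:xi}, the
operator in \eqref{eq:w2} sends $\xi^j$ to
\[
(n_1-j)\xi^{j+1}-J\Bigl(j\varepsilon+\frac{2(\kappa+\varepsilon^2)}{a}\Bigr)\xi^j
+(j-N)\Delta\,\xi^{j-1}.
\]
The coefficients of $\xi,\dots,\xi^{n_1}$ in \eqref{eq:w2} form a homogeneous system
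for the $r_j$. Its determinant vanishes for generic $(J,\Delta)$, hence identically.
For $\Delta=0$ the matrix is triangular, so a diagonal entry is zero. With
$\varepsilon=1-an_1/2$ and $l=n_1-j\ge0$, this means
\[
a\,n_1l=2(n_1-2+l).
\]
Here $l=0$ contradicts $n_1\ge3$, and $l\geq2$ gives $a\le1$. For $l=1$, the integer
$4/a$ equals $2n_1/(n_1-1)$, so $n_1=3$ and $N=0$. This proves the claim.

For $K_1$ take $\psi=z$. By the claim and \eqref{eq:ord}, the solution has no poles
at all. So it is a constant $r$, and $r(h+J)=\beta_0h+\gamma_1x$. The functions
$1,h,x$ are linearly independent on $\Gamma$, hence $\beta_0=\gamma_1=0$.

For $K_2$ take $\psi=z^2$. By the claim and \eqref{eq:ord}, the solution is regular
at $\infty_i$, and it vanishes there unless $\theta_i=0$. Write it as $W/x$. Then $W$
has no finite poles, and
\begin{equation}\label{eq:W}
\dot W+\bigl((2-a)h+J-\beta_1x\bigr)W=\gamma_0x-\bar\beta_1h .
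\end{equation}
Note that $\theta_1\theta_2=0$ if and only if $\gamma_2=0$.

Let $\gamma_2\ne0$. Then $W$ is a constant, and \eqref{eq:W} gives
$\beta_1=\gamma_0=0$. So $\theta_1=\theta_2=1/a$. The solution of \eqref{eq:w2}
cannot vanish at both points at infinity. By \eqref{eq:ord}, $2/a$ is an integer,
so $a=2$. This is case 6.

Let $\gamma_2=0$, so that $\beta_1\ne0$. Choose $D=-\beta_1$. Then $\theta_1=2/a$ and
$\theta_2=0$. Hence $W$ has at most a simple pole, at $\infty_2$, and
$W=r_0+r_1(ah+2\beta_1x)$. On $\Gamma$ we have $h(ah+2\beta_1x)=2E-J^2-2Jh$. So the
left side of \eqref{eq:W} equals
\[
r_1\bigl[(2-a)(2E-J^2)+(3a-4)Jh+4\beta_1Jx\bigr]+r_0\bigl[J+(2-a)h-\beta_1x\bigr].
\]
The three equations for $r_0,r_1$ are compatible only if
\[
(2-a)(2E-J^2)\bigl[(2-a)\gamma_0-|\beta_1|^2\bigr]
=J^2\bigl[(3a-4)\gamma_0+4|\beta_1|^2\bigr].
\]
Both sides must vanish identically. So either $a=2$ and $\gamma_0=-2|\beta_1|^2$, or
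$a=4$ and $\gamma_0=-\frac12|\beta_1|^2$. After a rotation which makes $\beta_1$
real, these are cases 5 and 7.
\end{proof}

\subsection{One eigenvalue}

Let $A=I$, and let $B$ be symmetric. If $B$ is scalar, we are in case 2. Otherwise
we use periods, because Lemma~\ref{lem:ve} does not apply for $\kappa=0$.

\begin{lemma}\label{lem:ax}
If $B$ has exactly two distinct eigenvalues, then $H$ belongs to case 1.
\end{lemma}

\begin{proof}
Take the symmetry axis of $B$ as the third axis. In \eqref{eq:nf} we have
$\beta_2=\beta_1=0\ne\beta_0$. Suppose that $H$ is of type (ii) or (iii), and
consider $\cH(n,m,1)$, for which $K=K_1-\frac12w^2$. With $k^2=2E$ we have
\[
\dot g=g^2-k^2,\qquad\dot x=gx,\qquad\dot z=gz .
\]
So $x/z$ and $G=z^2/(g^2-k^2)$ are first integrals, and $\{J,G\}=2G$. For the two
types, $h$ equals $g-J$ and $(g-J)/2$ respectively. The forms $gz\,\rmd t$ and
$xz\,\rmd t$ are exact, while
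\[
z\,\rmd t=\frac{\sqrt G\,\rmd g}{\sqrt{g^2-k^2}},\qquad
w^2\rmd t=\frac{(g-h)^2\,\rmd g}{G(g^2-k^2)^2}.
\]
A large circle in the $g$-plane lifts to a closed loop. Its period $\Pi_1$ is a
non-zero constant multiple of $J\sqrt G$. A small circle around $g=k$, run twice,
also lifts to a closed loop. Its period $\Pi_2$ is a non-zero constant multiple of
$J^2/(k^3G)$ or $(k^2-J^2)/(k^3G)$ respectively. Thus $\Pi_1^2\Pi_2$ depends on $J$,
contrary to Lemma~\ref{lem:per}.
\end{proof}

Now let the eigenvalues of $B$ be distinct. After subtracting the middle one, we have
\[
\sca{\bp}{B\bp}=\alpha\sca{\ba_1}{\bp}\sca{\ba_2}{\bp},\qquad\alpha\ne0,
\]
with real non-parallel unit vectors $\ba_1,\ba_2$. The quartic $b$ has four simple
roots on the Riemann sphere. They form two pairs, which give the complex conjugate
isotropic directions orthogonal to $\ba_1$ and to $\ba_2$. At a root $\zeta_0$, the
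difference $d$ of exponents of \eqref{eq:lin} satisfies
\[
d^2=\frac14-\frac{2c(\zeta_0)}{b'(\zeta_0)^2}.
\]
Rotations act on the binary quartics $b$ and $c$ by unimodular substitutions, so
$d^2$ does not depend on the frame. Its values at the two roots of a pair are
complex conjugate.

\begin{lemma}\label{lem:d}
At each root, $d^2=1$ or $d^2=4$.
\end{lemma}

\begin{proof}
Rotate the frame so that $\zeta_0=0$, and put $\beta=b'(0)$. Then
\[
\sca{\bM}{B\bp}=\tfrac12\beta(hx+ez)+\tfrac12\bar\beta(hy+fz)+\beta_0hz .
\]
The shift $h\mapsto h+\frac12(\beta x+\bar\beta y)$, $e\mapsto e-\bar\beta z$,
$f\mapsto f-\beta z$ leads to \eqref{eq:nf} with $\beta_2=0$, $\beta_1=\beta$ and
$\gamma_2=c(0)+\frac38\beta^2$. So $H$ is of type (ii), and $D^2=\beta^2d^2$ in
\eqref{eq:con}.

Consider $\cH(2,2,1)$, whose perturbation is $-w^2/2$. Along a phase curve,
\[
\frac{\rmd e}{e}=\beta\,\frac{\rmd x}{Y},\qquad w^2\rmd t=\frac{e^2\,\rmd x}{x^3Y}.
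\]
So $e$ is holomorphic at the two points $x=0$, $Y=\pm k$, with values $e_\pm\neq0$.
Small circles around these points lift to closed loops, and the residues are
\[
\Pi_\pm=\frac12\,\frac{\rmd^2}{\rmd x^2}\,\frac{e^2}{Y}\bigg|_{x=0}
=\pm\frac{\beta^2e_\pm^2}{2k^5}\bigl(3(J\mp k)^2+(1-d^2)k^2\bigr).
\]
We have $\{J,\Pi_\pm\}=-2\Pi_\pm$. By Lemma~\ref{lem:per}, $\Pi_+/\Pi_-$ does not
depend on $J$. It is a function of $J/k$, so we put $k=1$.

A primitive of $\rmd x/Y$ is $D^{-1}\log(DY+D^2x+\beta J)$, or $Y/(\beta J)$ if
$D=0$. In both cases $\partial_J\log(e_+/e_-)=-2/(J^2-d^2)$. Let $r_1,r_2$ be the
roots of $3(J-1)^2+1-d^2$, so that $r_1+r_2=2$. Our condition becomes
\[
\frac{r_1}{J^2-r_1^2}+\frac{r_2}{J^2-r_2^2}=\frac{2}{J^2-d^2}.
\]
If $r_1=r_2$, then $d^2=1$. Otherwise $r_1^2\ne r_2^2$, so $\{r_1,r_2\}=\{0,2\}$ and
$d^2=4$.
\end{proof}

\begin{lemma}\label{lem:sym}
The function $\Pi=\Pi^{(0)}+s\Pi^{(1)}$ is symmetric in $\zeta_1,\zeta_2$. For every
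choice of $Z$, the function $b^2Z'^4$ is a polynomial in $Z$.
\end{lemma}

\begin{proof}
Exchanging $\zeta_1$ and $\zeta_2$ changes the signs of $x,g,e$ and $\rmd t$, and it
preserves $K^{(j)}$. So the residue at $\zeta_2$ is $-\Pi(\zeta_2,\zeta_1)$. By
Lemma~\ref{lem:per}, at fixed $k$ the functions $\Pi$ and
$\Theta=\Pi(\zeta_1,\zeta_2)-\Pi(\zeta_2,\zeta_1)$ are dependent.

Expand them in powers of $\eta=\zeta_2-\zeta_1$. The coefficients are rational in
$\zeta_1$. Indeed, $X$ does not depend on the choice of $Z$, and we may take
$Z=\zeta-\zeta_1+O((\zeta-\zeta_1)^3)$. The Taylor coefficients of this $Z$ are
polynomials in $V$ and its derivatives at $\zeta_1$.

By \eqref{eq:Pi}, $\Pi=12k^{-1}b^2\eta^{-4}+\cdots$. If $\Theta\neq0$, its leading
term $\vartheta(\zeta_1)\eta^j$ has odd $j$, because $\Theta$ is antisymmetric. The
leading term of the Jacobian gives $j(b^2)'\vartheta+4b^2\vartheta'=0$. So $\vartheta$
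is a multiple of $b^{-j/2}$, which is not rational, as $b$ has simple roots. Hence
$\Theta=0$.

The function $(Z_1-Z_2)^4\Pi$ is a polynomial of degree at most four in $Z_2$. By
symmetry it is a polynomial in both $Z_1$ and $Z_2$. Putting $Z_2=Z_1$ and using
\eqref{eq:Pi}, we get the second claim.
\end{proof}

\begin{lemma}\label{lem:tri}
If the eigenvalues of $B$ are distinct, then $H$ belongs to case 4 or 8.
\end{lemma}

\begin{proof}
Choose a frame in which $\deg b=4$. Then $V=O(\zeta^{-4})$, so \eqref{eq:lin} is
Fuchsian, and $Z$ is locally injective on the sphere outside the roots of $b$.

Suppose that a logarithm occurs at a root $\zeta_0$. By Lemma~\ref{lem:d}, we can
choose $Z$ to be $\log(\zeta-\zeta_0)$ plus a function with a pole at $\zeta_0$. Then
$b^2Z'^4=P(Z)$ is single-valued near $\zeta_0$. So the polynomial $P$ is periodic,
hence constant. But $b^2Z'^4$ has a pole at $\zeta_0$, a contradiction.

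Thus $Z$ is a rational function. Its critical points are the roots with $d^2=4$, and
they are simple. There are $2\deg Z-2$ of them, so $\deg Z\le3$. Choose $Z$ finite
at the roots and at infinity. Then the zeros of $b^2Z'^4=P(Z)$ are exactly the four
roots. So the roots form a union of fibres of $Z$.

If $\deg Z=3$, all four roots are double points of their fibres. This is impossible,
because a fibre has total multiplicity three.

If $\deg Z=2$, the critical points form one of our pairs, say that of $\ba_1$, and the
other pair is a fibre. The involution which preserves $Z$ is induced by the half-turn
about $\ba_1$. It exchanges the roots of the other pair, so the half-turn preserves
the line of $\ba_2$. Hence $\ba_1\perp\ba_2$.

The Schwarzian derivative of $Z$ is $2V$, and $V$ determines $c$. A function $Z$ of
degree one or two is determined by its critical points up to a homography. So, for a
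given $B$ and up to multiples of $I$, there is at most one admissible $C$ if
$\ba_1\not\perp\ba_2$. There are at most three if $\ba_1\perp\ba_2$. These candidates
do not depend on $s$. One of them is always given by the Lyapunov Hamiltonian $H_L$.

If $\ba_1\perp\ba_2$, take these vectors as the third and the first axis. Modulo
Casimirs,
\[
H_L=\tfrac12\sca{\bM}{\bM}+\tfrac12\alpha(M_1p_3+M_3p_1)-\tfrac38\alpha^2(p_1^2+p_3^2).
\]
The shift $M_1\mapsto M_1-\frac12\alpha p_3$, $M_3\mapsto M_3+\frac12\alpha p_1$ turns
$2H_L$ into $\sca{\bM}{\bM}+2\alpha M_3p_1-\alpha^2p_3^2$. Hence
$H_L-\frac32\alpha^2p_3^2$ belongs to case 8, and by symmetry so does
$H_L-\frac32\alpha^2p_1^2$. Both are integrable on $\cM_0$, so they are the other two
candidates.
\end{proof}

Lemmas~\ref{lem:3}--\ref{lem:tri} prove the first statement of Theorem~\ref{thm:A}.
Conversely, cases 1--5 are integrable on every $\cM_s$: apply Lemma~\ref{lem:Z} to
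their homogeneous integrals on the leaves $\chi=s+\delta$, $\rho=1$. In cases 6--8,
$F$ is independent of $H$ on $\cM_0$, because their parts of highest degree in $\bM$
are independent. This completes the proof.

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

\begin{lemma}\label{lem:s}
Cases 6, 7 and 8 are not integrable on $\cM_s$ for $s\ne0$.
\end{lemma}

\begin{proof}
Suppose the contrary. In cases 6 and 7, consider the families $\cH(1,1,1)$ built for
$\cM_s$ and for $\cM_0$. Both are integrable, and they differ by $-s\delta^2w$. Apply
Lemma~\ref{lem:ex} to the first family, taking as $\Sigma$ the integral
$F_0+\delta F_1+\cdots$ of the second. It follows that $\{F_0,w\}$ is exact.

By non-degeneracy, $\rmd F_0=\lambda_1\rmd H^0+\lambda_2\rmd J$, where the $\lambda_i$
are rational integrals of $H^0$ and $\lambda_2\neq0$. So
$\{F_0,w\}=\lambda_1\dot w-\lambda_2w$, and $w$ is exact. Hence $\dot R-gR=1$ has a
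solution without finite poles. In both cases $\theta_1=\frac12$ and
$\theta_2\in\{0,\frac12\}$. By \eqref{eq:ord}, $R$ vanishes at $\infty_1$ and is
regular at $\infty_2$. So $R=0$, which is absurd.

In case 8, Lemma~\ref{lem:sym} holds for both $s$ and $0$, so $\Pi^{(1)}$ is symmetric.
As in that lemma, \eqref{eq:Pi} shows that $bZ'^2$ is a polynomial in $Z$. Here
$\deg Z=2$. Indeed, case 8 has $\beta_1=\alpha/2$ and $\gamma_2=0$ relative to the
third axis, as $H_L$ has relative to either $\ba_i$. Relative to the first axis, the
extra term $-\frac32\alpha^2p_3^2$ gives $\gamma_2=-\frac32\beta_1^2$, that is,
$d^2=4$. At a critical point of $Z$ the function $bZ'^2$ has a zero of order three,
whereas a polynomial in $Z$ has even order. This is a contradiction.
\end{proof}

By Theorem~\ref{thm:A} and Lemma~\ref{lem:s}, integrability on one leaf $\cM_s$ with
$s\ne0$ holds exactly in cases 1--5, and these cases are integrable.

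It remains to start from an additional integral $F$ which is meromorphic near the
origin. The vector field \eqref{eq:K} is homogeneous, so
$F(\delta\bM,\delta\bp)\in\C(\bM,\bp)((\delta))$ is also a first integral.
Lemma~\ref{lem:Z}, with $H,H_1,H_2$ as the $f_i$, gives a rational integral
independent of them. Its restriction to the leaf $H_1=\chi$, $H_2=\rho$ is defined
and independent of $H$ for all $(\chi,\rho)$ outside an algebraic curve. We choose such
a leaf with real $\chi\ne0$ and $\rho>0$. It is homothetic to some $\cM_s$ with
$s\ne0$. Theorem~\ref{thm:B} follows.

\section{Remarks and Comments}

Theorem~\ref{thm:B} covers integrals which are only real analytic, or real meromorphic,
near the origin of $\R^6$. For the heavy top, the passage to real integrals needs loops
close to a homoclinic orbit \cite{MP}. Here homogeneity does this work. On a single leaf
our statements concern rational integrals, in particular polynomial ones of any degree.
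We make no claim about transcendental integrals defined on one leaf only.

The reality of $H$ is essential. The limit systems see only the coefficients of positive
weight, and the contradictions come from their conjugates, such as $\bar\beta_2$ in
$K_4$. Integrable Hamiltonians with complex coefficients do exist \cite{So2,WE}, and we
have not classified them.

Equation \eqref{eq:lin} explains the origin of case 8. Among the Hamiltonians with $A=I$
and distinct eigenvalues of $B$, the Lyapunov case corresponds to a ratio of solutions
$Z$ of degree one, and case 8 to degree two. The latter requires $\ba_1\perp\ba_2$, which
means that the eigenvalues of $B$ form an arithmetic progression.

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:Z}}

After multiplication by a power of $\delta$, we have $F\in\K[[\delta]]$. Let $j$ be the
order in $\delta$ of $\rmd f_1\wedge\dots\wedge\rmd f_k\wedge\rmd F$. If $j=0$, we are
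done. Otherwise the constant terms satisfy a polynomial relation $P=0$, which we choose
of least degree in the last argument. Then $\partial P/\partial F$ does not vanish on the
constant terms. Replacing $F$ by $P(f_1,\dots,f_k,F)/\delta\in\K[[\delta]]$ lowers $j$ by
one, and we repeat.

\subsection{Equation \eqref{eq:S}}

Put $g=J(1-\tau)$ and $S=J^3\sum_{j=0}^3s_j\tau^j$. With $q=1+4\kappa>1$, formula
\eqref{eq:Q} gives
\[
Q/J^2=Q_0-\tfrac12(q+1)\tau+\tfrac12q\tau^2,\qquad Q_0=\frac a2-\frac{E}{J^2}.
\]
The coefficients of $\tau^4,\dots,\tau^0$ in \eqref{eq:S} give
\begin{gather*}
(q+4)s_3=6|\beta_2|^2-q\gamma_0,\qquad
(q+3)s_3-2s_2=2|\beta_2|^2-\tfrac12(q+1)\gamma_0,\\
(q-4)s_1=2\lambda Q_0-(q+5)s_2,\qquad\text{where }\lambda=\gamma_0+3s_3,\\
2s_1+(q-2)s_0=2Q_0s_2,\qquad(3-q)s_0=2Q_0s_1 .
\end{gather*}
By the first line, $s_3$, $s_2$ and $\lambda$ do not depend on $Q_0$. Eliminating $s_0$
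and $s_1$, we obtain
\[
\bigl(2\lambda Q_0-(q+5)s_2\bigr)\bigl(3-q+(q-2)Q_0\bigr)=(q-4)(3-q)s_2Q_0
\]
identically in $Q_0$. If $q\ne3$, the free term gives $s_2=0$, and then $\lambda=0$. If
$q=3$, the first factor vanishes, with the same result. So $s_2=0$ and $s_3=-\gamma_0/3$.
The first line becomes
\[
9|\beta_2|^2=(q-2)\gamma_0,\qquad12|\beta_2|^2=(q-3)\gamma_0 .
\]
Hence $\gamma_0=-3|\beta_2|^2$ and $(q+1)|\beta_2|^2=0$, so $\beta_2=0$.

\begin{thebibliography}{99}\small
\bibitem{Bo} A.~V. Borisov, Necessary and sufficient conditions of Kirchhoff equation
integrability, \emph{Regul. Chaotic Dyn.} 1(2):61--76, 1996.
\bibitem{BM} A.~V. Borisov and I.~S. Mamaev, \emph{Rigid Body Dynamics}, RCD, Izhevsk, 2001.
\bibitem{Hu} \'E. Husson, Recherche des int\'egrales alg\'ebriques dans le mouvement d'un
solide pesant autour d'un point fixe, \emph{Ann. Fac. Sci. Toulouse (2)} 8:73--152, 1906.
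\bibitem{KO} V.~V. Kozlov and D.~A. Onishchenko, Nonintegrability of Kirchhoff's equations,
\emph{Dokl. Akad. Nauk SSSR} 266(6):1298--1300, 1982.
\bibitem{KT} V.~V. Kozlov and D.~V. Treshchev, Polynomial integrals of Hamiltonian systems
with exponential interaction, \emph{Math. USSR-Izv.} 34:555--574, 1990.
\bibitem{MP} A.~J. Maciejewski and M. Przybylska, Differential Galois approach to the
non-integrability of the heavy top problem, \emph{Ann. Fac. Sci. Toulouse Math. (6)}
14(1):123--160, 2005.
\bibitem{Mon} R. Montgomery, How much does the rigid body rotate? A Berry's phase from the
18th century, \emph{Amer. J. Phys.} 59:394--398, 1991.
\bibitem{Mo} J.~J. Morales-Ruiz, \emph{Differential Galois Theory and Non-Integrability of
Hamiltonian Systems}, Birkh\"auser, Basel, 1999.
\bibitem{Sa1} S.~T. Sadetov, Integrability conditions for the Kirchhoff equations,
\emph{Vestnik Moskov. Univ. Ser. 1 Mat. Mekh.} (3):56--62, 1990.
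\bibitem{Sa2} S.~T. Sadetov, Algebraic integrals and adiabatic invariants of the Kirchhoff
equations, \emph{Dokl. Akad. Nauk} 342(2):172--174, 1995; The fourth algebraic integral of
Kirchhoff's equations, \emph{J. Appl. Math. Mech.} 64(2), 2000.
\bibitem{Sal} T.~V. Sal'nikova, Integrability of the Kirchhoff equations in the symmetrical
case, \emph{Vestnik Moskov. Univ. Ser. 1 Mat. Mekh.} (4):68--71, 1985.
\bibitem{So1} V.~V. Sokolov, A new integrable case for the Kirchhoff equation,
\emph{Teoret. Mat. Fiz.} 129(1):31--37, 2001.
\bibitem{So2} V.~V. Sokolov, A generalized Kowalevski Hamiltonian and new integrable cases on
$e(3)$ and $so(4)$, arXiv:nlin/0110022.
\bibitem{ST} V.~V. Sokolov and A.~V. Tsiganov, On the Lax pairs for the generalized
Kowalewski and Goryachev-Chaplygin tops, arXiv:nlin/0111035.
\bibitem{WE} T. Wolf and O.~V. Efimovskaya, Classification of integrable quadratic
Hamiltonians on $e(3)$, arXiv:nlin/0302001.
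\bibitem{Zi} S.~L. Ziglin, Branching of solutions and non-existence of first integrals in
Hamiltonian mechanics I, II, \emph{Funct. Anal. Appl.} 16:181--189, 1982; 17:6--17, 1983.
\end{thebibliography}
\end{document}
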